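\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper,total={5.7in,8.8in}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\Cu}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathsf E}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
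\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\re}{Re}

\title{A non-abelian Hodge theorem for multiplicative quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every multiplicative quiver variety with generic parameter is diffeomorphic to a complex integrable system, namely to a moduli space of one-dimensional sheaves near a nodal curve in a symplectic surface. In particular it has the homotopy type of an explicit projective variety. The quiver and the dimension vector are arbitrary.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $Q$ be a quiver and let $\Lambda^q(Q)$ be the multiplicative preprojective algebra of Crawley-Boevey and Shaw~\cite{CBS}. Its moduli spaces of representations, the multiplicative quiver varieties, are symplectic~\cite{VdB,Yam}. Bozec, Calaque and Scherotzke~\cite{BCS} constructed a $2$-Calabi--Yau structure on a dg-version of $\Lambda^q(Q)$, by gluing one block for each arrow. The Calabi--Yau property governs the local geometry of these varieties, which is that of ordinary quiver varieties~\cite{KaSc}.

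Much less is known about their global shape. A smooth Nakajima variety is diffeomorphic to a manifold that retracts onto a projective variety~\cite{Nak}. By non-abelian Hodge theory, a smooth character variety is diffeomorphic to a Hitchin system, which retracts onto its nilpotent cone~\cite{Hit1,Sim90}. These two facts underlie much of what we know about the topology of both families. Bezrukavnikov and Kapranov~\cite{BK} showed that a multiplicative quiver variety parametrizes microlocal sheaves on a nodal curve $X$ with dual graph $Q$. It is therefore the ``character variety of $X$'', and one would like to have the corresponding Hitchin system.

There is a natural candidate. Plumb the cotangent bundles of the components $X_i$ of $X$ into a holomorphic symplectic surface $S\supset X$. Given a dimension vector $\alpha$, let $N$ be the projective moduli space of stable sheaves on $S$ with support cycle $\sum\alpha_iX_i$, and with degree determined by $q$. Precise definitions are in section~\ref{sec:moduli}.

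\begin{theorem}\label{main}
Let $Q$ be any quiver, $\alpha$ any dimension vector, and $q$ a parameter that is generic for $\alpha$. The multiplicative quiver variety $M$ is diffeomorphic to an open neighbourhood of $N$ in the moduli space of sheaves on $S$. This neighbourhood is holomorphic symplectic, has a proper lagrangian fibration, and deformation retracts onto the fibre $N$. In particular, $M$ is homotopy equivalent to the projective variety $N$.
\end{theorem}

Loops are allowed, and so are components of positive genus. For one loop and $\alpha=1$, the theorem compares $\{1+ab\neq0\}\subset\C^2$ with a neighbourhood of a nodal fibre in an elliptic surface. One consequence is that the diffeomorphism type of $M$ does not depend on the generic parameter $q$ when $\alpha$ is indivisible (Corollary~\ref{cor:indep}).

The usual proofs are not available here. Scaling the fibres of one $T^*X_i$ does not extend to $S$. Moreover, by the Hodge index theorem, $S$ is in general not contained in any projective surface. We proceed as follows.
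\begin{enumerate}
\item We define a Maurer--Cartan equation depending on a parameter $\hbar\geq0$. Its solutions give representations of $\Lambda^q(Q)$ for $\hbar>0$, and sheaves on $S$ for $\hbar=0$.
\item We show that its deformation theory is uniform in $\hbar$. This embeds a fixed neighbourhood of $N$ into $M$, for every small $\hbar$.
\item We show that, under these embeddings, approaching $N$ is the same as having size $e^{o(1/\hbar)}$ in the affine variety $M$.
\item We deduce that small neighbourhoods of $N$ and large balls in $M$ are nested in one another, which forces them to be diffeomorphic.
\end{enumerate}
The diffeomorphism is not canonical, and we do not construct harmonic metrics.

\subsection*{Description of the paper}

Section~\ref{section-def} introduces the equation, after the two moduli spaces have been defined in section~\ref{sec:moduli}. Section~\ref{sec:uniform} contains the analysis, which rests on an explicit parametrix. In section~\ref{sec:growth} we prove the growth criterion, using the maximum principle. In section~\ref{sec:limits} we show that every connected component of $M$ reaches $N$ as $\hbar\to0$. Section~\ref{sec:comparison} proves Theorem~\ref{main} and lists some open questions.

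\subsection*{Related works}

The closest result is due to Dancso, McBreen and Shende~\cite{DMS}, following a proposal of Hausel and Proudfoot. They compare the two spaces for $\alpha=(1,\dots,1)$, where $N$ is a compactified Jacobian and both sides are obtained by abelian reduction. They also prove $P=W$ in that case. For star-shaped quivers and the dimension vectors of the Deligne--Simpson problem, $M$ is a character variety~\cite{CBS,Yam} and Simpson's theory~\cite{Sim90} applies. For general quivers, McGerty and Nevins~\cite{MN} found generators for the pure part of the cohomology. We know of no earlier Dolbeault model for general $Q$ and $\alpha$.

We borrow several ideas. The interpolation by $\hbar$-connections is due to Deligne and Simpson~\cite{Sim97}. Boalch~\cite{Boalch} recognized the block attached to an arrow as a space of Stokes data. A different Riemann--Hilbert functor to $\Lambda^q(Q)$-modules was given by Crawley-Boevey~\cite{CB}. Our boundary conditions are those of a Witten complex at a saddle point~\cite{Wit}. The relation between growth of monodromy and spectral curves is the theme of~\cite{KNPS}, which inspired section~\ref{sec:growth}. We also adapt the methods of Kuranishi~\cite{Kur} and Langton~\cite{Lan}, and use the Mazur--Stallings swindle~\cite{Sta}.

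\section{Two moduli spaces}\label{sec:moduli}

We work over $\C$ and write $\ii=\sqrt{-1}$.

\subsection{Recollection on multiplicative quiver varieties}

Let $Q$ be a finite quiver with vertex set $I$. An arrow $e$ has a source $s=s(e)$ and a target $t=t(e)$. Fix integers $g_i\geq0$ and $q\in(\C^\times)^I$. A \emph{representation} consists of finite-dimensional vector spaces $V_i$, automorphisms $A_{ik},B_{ik}$ of $V_i$, and maps $a_e:V_s\to V_t$ and $b_e:V_t\to V_s$ with $1+a_eb_e$ invertible, such that
\begin{equation}\label{relation}
\prod_{k=1}^{g_i}A_{ik}B_{ik}A_{ik}^{-1}B_{ik}^{-1}\prod_{t(e)=i}(1+a_eb_e)\prod_{s(e)=i}(1+b_ea_e)^{-1}=q_i
\end{equation}
for all $i$, the products being taken in a fixed order. When all $g_i$ vanish, these are the $\Lambda^q(Q)$-modules. Taking determinants shows that the dimension vector $\beta$ satisfies $q^\beta:=\prod q_i^{\beta_i}=1$.

Fix $\alpha\in\Z^I$ with positive entries. We assume that $q$ is \emph{generic}: $q^\alpha=1$, and $q^\beta\neq1$ for $0<\beta<\alpha$. Then every representation of dimension $\alpha$, over any field containing $\C$, is simple. Their moduli space $M$ is a smooth affine variety, empty or of pure dimension
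\[
d=2+2\sum_e\alpha_{s(e)}\alpha_{t(e)}+\sum_i(2g_i-2)\alpha_i^2,
\]
see~\cite{CBS,Yam,BK}. We fix a closed embedding of $M$ in an affine space, write $|\rho|$ for the norm of $\rho\in M$, and set $M_R=\{|\rho|\leq R\}$. We also fix $\lambda\in\C^I$ with $q_i=e^{-2\pi\ii\lambda_i}$. Thus $\lambda\cdot\alpha\in\Z$.

\subsection{Sheaves on a plumbing}

Choose compact Riemann surfaces $X_i$ of genus $g_i$. For each arrow $e$ choose a coordinate disc in $X_{s(e)}$ and one in $X_{t(e)}$, all these discs having disjoint closures. Identify each of them with $\Delta=\{|z|<5\}$. We write $z=x+\ii y$ and $\square_r=\{|x|,|y|\leq r\}$.

Choose conformal metrics on the $X_i$ that are euclidean on the discs, and let $T_i\subset T^*X_i$ consist of the covectors of length $<1/4$. Over the two discs of $e$, map $T_s$ to $T^*\Delta$ by $(z,p)\mapsto(z,p)$, and map $T_t$ to $T^*\Delta$ by $(z,p)\mapsto(z,p+z)$. Identify the points that have the same image; they lie over $|z|<1/2$. Doing this for all $e$ gives a holomorphic symplectic surface $S$. The zero sections form a nodal curve $X\subset S$ with dual graph $Q$.

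By a \emph{sheaf} we mean a coherent sheaf on $S$, pure of dimension one, with compact support. By the spectral correspondence it amounts to the following \emph{Higgs data}, with spectra in $S$:
\begin{itemize}
\item a Higgs bundle $(\mathcal E_i,\Phi_i)$ on the complement in $X_i$ of the squares $\square_1$, for each $i$;
\item a Higgs bundle $(\mathcal E_e,\Phi_e)$ on the interior of $\square_3$, for each $e$;
\item isomorphisms $(\mathcal E_e,\Phi_e)\simeq(\mathcal E_s,\Phi_s)\oplus(\mathcal E_t,\Phi_t+z\,dz)$ outside $\square_1$.
\end{itemize}
Set $\rk F=(\rk\mathcal E_i)_i$. A sheaf $F$ is set-theoretically supported on $X$ exactly when all the $\Phi_i$ are nilpotent. In this case we set $\deg F=\chi(F)-\sum_i(1-g_i)\rk\mathcal E_i$.

Choose $\zeta\in\mathbb Q^I$ such that $\zeta\cdot\alpha=\lambda\cdot\alpha$, and $\zeta\cdot\beta\notin\Z$ for $0<\beta<\alpha$. This is possible because $q$ is generic. Put $\deg_\zeta F=\deg F-\zeta\cdot\rk F$.

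\begin{definition}
$N$ is the moduli space of sheaves $F$ supported on $X$, with $\rk F=\alpha$ and $\deg_\zeta F=0$, that are \emph{stable}: $\deg_\zeta F'<0$ for all $0\neq F'\subsetneq F$.
\end{definition}

By Cayley--Hamilton these are sheaves on the projective curve $\sum\alpha_iX_i$. After twisting by a sufficiently ample line bundle on this curve, stability becomes slope stability for a polarization, and there are no strictly semistable sheaves. Hence $N$ is projective~\cite[Theorem 1.21]{Sim94}. We give it the reduced structure.

Coherent sheaves with compact support have semi-universal deformations~\cite{ST}. For simple sheaves these glue to an analytic moduli space, not necessarily Hausdorff. Neighbourhoods of $N$ are taken in that space.

\section{A family of Maurer--Cartan equations}\label{section-def}

\subsection{The equation}

A \emph{bundle} $\E$ is a family of smooth hermitian vector bundles $\E_i$ on the $X_i$, with unitary trivializations over the discs, and with connections $\nabla$ that are trivial over the discs. The connections need not be unitary. We set $\deg\E=\sum\deg\E_i$.

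Given two bundles, let $\A^k(\E,\E')$ be the space of tuples $u=(u_i,u_e^+,u_e^-)$ of continuous $k$-forms, where
\begin{itemize}
\item $u_i$ is a form on $X_i$ with values in $\Hom(\E_i,\E'_i)$;
\item $u_e^+$ is a form on $\square_3$ with values in $\Hom(\E_s,\E'_t)$, which vanishes for $|y|\geq1$;
\item $u_e^-$ is a form on $\square_3$ with values in $\Hom(\E_t,\E'_s)$, which vanishes for $|x|\geq1$.
\end{itemize}
Over the square $\square_3$ of $e$ we view $u$ as the matrix $\left(\begin{smallmatrix}u_s&u_e^-\\u_e^+&u_t\end{smallmatrix}\right)$, and we compose by multiplying matrices. This makes sense because a product of two off-diagonal blocks is supported in $\square_1$, and so extends by zero to $X_s$ or $X_t$. We use the uniform norm, with $|dz|=1$ and $|d\bar z|=\kappa$ over the discs, and with the same ratio elsewhere. The constant $\kappa>0$ will be fixed in Proposition~\ref{parametrix}.

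For $\hbar\geq0$, let $D_\hbar$ act on $u_i$ by $\nabla^{0,1}+\hbar\nabla^{1,0}$, and on $u_e^\pm$ by $\bar\partial+\hbar\partial\pm z\,dz\wedge$. Its domain consists of those $u$ for which the distribution $D_\hbar u$ lies in $\A$. It is a closed operator.

\begin{lemma}\label{dense}
Smooth elements are dense in the domain of $D_\hbar$ for the graph norm.
\end{lemma}
\begin{proof}
Using a partition of unity, we may assume that $u$ is a single block with small support, in a chart where the principal part of $D_\hbar$ has constant coefficients. If it is a block $u^+$, translate it slightly, towards the real axis and away from the imaginary axis. If it is a block $u^-$, exchange the two axes. The translate is defined near all of $\square_3$, and vanishes near the set where it is required to. Now convolve with a mollifier.
\end{proof}

In particular $D_\hbar$ satisfies the Leibniz rule on its domain. Choose scalar $2$-forms $\omega_i$, each supported in a small disc of $X_i$ away from the others, with $\frac{\ii}{2\pi}\int\omega_i=\lambda_i$. For $\xi\in\A^1(\E,\E)$ in the domain, set
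\[
\Cu_\hbar(\xi)=\hbar(\nabla^2-\omega)+D_\hbar\xi+\xi^2.
\]
We call $\xi$ a \emph{solution at $\hbar$} if $\Cu_\hbar(\xi)=0$. Given $\xi$ on $\E$ and $\xi'$ on $\E'$, we write $Du=D_\hbar u+\xi'u-(-1)^ku\xi$ for $u\in\A^k(\E,\E')$. Then
\begin{equation}\label{square}
D^2u=\Cu_\hbar(\xi')u-u\,\Cu_\hbar(\xi).
\end{equation}
So the solutions at $\hbar$ form a dg-category. A \emph{morphism} is a closed element of degree $0$. An invertible $g\in\A^0(\E,\E')$ in the domain acts by $g\cdot\xi=g\xi g^{-1}-(D_\hbar g)g^{-1}$, and this conjugates $\Cu_\hbar(\xi)$.

The functional $\Tr u=\frac{\ii}{2\pi}\sum_i\int_{X_i}\tr u_i$ on $\A^2(\E,\E)$ vanishes on graded commutators and on the image of $D_\hbar$. It will play the role of the Calabi--Yau structure. By Chern--Weil theory,
\begin{equation}\label{trace}
\Tr\Cu_\hbar(\xi)=\hbar(\deg\E-\lambda\cdot\rk\E).
\end{equation}

\subsection{Solutions at $\hbar>0$}\label{subsec:betti}

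\begin{proposition}\label{betti}
A solution $\xi$ at $\hbar>0$ defines a representation $\Mon_\hbar(\xi)$ of dimension $\rk\E$, which depends holomorphically on $\xi$. Morphisms of solutions are the same as morphisms of representations.
\end{proposition}
\begin{proof}
On the square of $e$, the equation says that the connection
\[
\nabla^e=d+\xi^{0,1}+\hbar^{-1}\big(\xi^{1,0}+\diag(0,z)\,dz\big)
\]
on $\E_s\oplus\E_t$ is flat. On $X_i$, outside the squares $\square_1$, it says that $\nabla^i=\nabla+\xi_i^{0,1}+\hbar^{-1}\xi_i^{1,0}$ has curvature $\omega_i$. These connections are only continuous, but mollifying shows that their holonomy has the usual properties.

Let $W$ be the space of flat sections of $\nabla^e$. The subbundle $\E_t$ is flat for $x\geq1$ and for $x\leq-1$, which gives subspaces $W_r,W_l\subset W$. The subbundle $\E_s$ is flat for $y\geq1$ and for $y\leq-1$, which gives $W_u,W_d\subset W$. Looking at the four corners, we see that adjacent subspaces are complementary. Evaluation at the corner $3+3\ii$ identifies $W=W_u\oplus W_r$ with the sum $V_s\oplus V_t$ of the fibres there. Define $a=a_e$ and $b=b_e$ by
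\[
W_l=\{(bv,v):v\in V_t\},\qquad W_d=\{(v,-av):v\in V_s\}.
\]
Follow $\partial\square_3$ counterclockwise. Up to the single-valued factor $e^{-z^2/2\hbar}$, the flat sections of $\nabla^t$ along the four sides are $W/W_u$, $W_l$, $W/W_d$ and $W_r$. The monodromy is therefore $(0,v)\mapsto(bv,v)\mapsto(0,v+abv)$. In the same way $\nabla^s$ has monodromy $(1+ba)^{-1}$. The monodromy of $\nabla^i$ around the support of $\omega_i$ is $q_i^{-1}$. Transporting everything to a base point along a fixed standard system of paths gives~\eqref{relation}.

A morphism of representations gives flat homomorphisms for the $\nabla^i$, and flat homomorphisms for the $\nabla^e$ that respect the four subspaces. The latter satisfy the vanishing conditions defining $\A^0$, and their diagonal blocks agree with the former outside $\square_1$. The converse is clear.
\end{proof}

\subsection{Solutions at $\hbar=0$}

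A solution $\xi$ at $\hbar=0$ defines holomorphic structures $\nabla^{0,1}+\xi^{0,1}$, and Higgs fields $\Phi_i=\xi_i^{1,0}$ and $\Phi_e=\xi^{1,0}+\diag(0,z)\,dz$. Assume that their spectra lie in $S$. Outside $\square_1$ the field $\Phi_e$ is block triangular, and its diagonal blocks have disjoint spectra, so it splits canonically. We get the Higgs data of a sheaf $F$, and we say that $\xi$ \emph{represents} $F$.

Call $\xi$ \emph{$\delta$-small} if $|\xi^{1,0}|<\delta$ everywhere and $|\xi|<\delta$ on the squares $\square_3$.

\begin{proposition}\label{dolbeault}
\begin{enumerate}
\item If $\xi,\xi'$ represent $F,F'$, the cohomology of $D$ on $\A(\E,\E')$ is $\Ext^*_S(F,F')$. If $\xi,\xi'$ are smooth, it is also computed by smooth forms.
\item A sheaf $F$ supported on $X$ has a smooth $\delta$-small representative for every $\delta>0$. Any representative satisfies $\deg\E=\deg F$.
\item If $\xi$ represents $F\in N$, then $H^0=\C$, $\dim H^1=d$, and the image of $D$ in $\A^2(\E,\E)$ is $\ker\Tr$.
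\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $|z|>1/2$, the Higgs bundles on a square split according to their spectra. On forms that are off-diagonal for these splittings, $D=\bar\partial+\mathrm{ad}\,\Phi$ with $\mathrm{ad}\,\Phi$ holomorphic and invertible. Its inverse is a contracting homotopy that preserves supports. The vanishing conditions, and the truncation at $\partial\square_3$, only concern these forms, so they do not affect cohomology. What remains is the Dolbeault resolution of the complex $\mathcal Hom(\mathcal E,\mathcal E')\to\mathcal Hom(\mathcal E,\mathcal E')\otimes\Omega^1$ of the Higgs data, which computes $\Ext_S^*(F,F')$.

(2) The subbundle $\ker(\Phi_e-z\,dz)^n\subset\mathcal E_e$, for $n\gg0$, extends $\mathcal E_t$ over the square, and the quotient extends $\mathcal E_s$. We get nilpotent Higgs bundles on the closed surfaces $X_i$, and take these as the $\E_i$, with $\nabla^{0,1}=\bar\partial$. In holomorphic frames
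\[
\Phi_e=\begin{pmatrix}\Phi_s&0\\c&\Phi_t+z\,dz\end{pmatrix}.
\]
For $z\neq0$ a unique holomorphic lower block unipotent matrix conjugates $\Phi_e$ to its diagonal part. Cutting this matrix off near $0$ gives a smooth representative with $\xi_i=\Phi_i$, with $\xi_e^-=0$, and with $\xi_e^+$ supported near $0$.

Choose the frames and metrics adapted to the kernel filtrations of the $\Phi_i$. Rescaling the graded pieces makes the $\Phi_i$ as small as we like. Next rescale the frames on the target discs by a constant, and the metrics by conformal factors. This makes the $\xi_e^+$ small and leaves $|\Phi_i|$ unchanged.

Scaling $c$ to zero in a flat family shows that $\chi(F)=\sum\chi(\E_i)$, that is, $\deg F=\deg\E$. By (1), any other representative is isomorphic to this one. Approximate the isomorphism by a smooth one and apply~\eqref{trace} with $\hbar=1$ to see that the degrees agree.

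(3) We have $H^0=\C$ by stability, and $\dim H^2=1$ by Serre duality. As $\Tr$ is non-zero and vanishes on the image of $D$, this image is $\ker\Tr$. For the representative above, the complex is filtered by its blocks. The block $i$ has Euler characteristic $(2-2g_i)\alpha_i^2$. An off-diagonal block computes, in degree $1$, the cokernel of a holomorphic matrix of size $\alpha_s\alpha_t$ of the form $\pm z+\text{nilpotent}$. This cokernel has length $\alpha_s\alpha_t$. The Euler characteristic is thus $2-d$.
\end{proof}

\begin{definition}
Let $\rho_n\in M$, and let $\hbar_n>0$ tend to $0$. We say that $(\rho_n,\hbar_n)$ \emph{converges} to a sheaf $F$ if, on some bundle, there are solutions $\xi_n$ at $\hbar_n$ with $\Mon_{\hbar_n}(\xi_n)=\rho_n$ that converge uniformly to a representative $\xi$ of $F$.
\end{definition}

\begin{remark}\label{anyrep}
We may then take for $\xi$ any representative $\xi'$ of $F$. Indeed, write $\xi'=g\cdot\xi$. By Lemma~\ref{dense} there are smooth $g_n\to g$ with $D_0g_n\to D_0g$. Repeating terms if necessary, we also have $D_{\hbar_n}g_n\to D_0g$, and then $g_n\cdot\xi_n\to\xi'$.
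\end{remark}

\section{Uniform deformation theory}\label{sec:uniform}

\subsection{The parametrix}

\begin{proposition}\label{parametrix}
There are $\kappa,\delta_0>0$ with the following property. For any two bundles there are operators $K_\hbar$ of degree $-1$ on $\A(\E,\E')$, for $0\leq\hbar\leq\kappa$, such that for all $\delta_0$-small $\xi,\xi'$,
\[
DK_\hbar+K_\hbar D=1-\sR-\sS,\qquad\|\sS\|\leq1/8.
\]
The operator $\sR$ is compact and norm continuous in $(\hbar,\xi,\xi')$. The operators $K_\hbar$ and $\sS$ are uniformly bounded and strongly continuous in these variables.
\end{proposition}
\begin{proof}
By Lemma~\ref{dense} it is enough to check the identity on smooth forms; it then follows that $K_\hbar$ preserves the domain. Let $P$ be the Cauchy transform: $P(d\bar z\wedge u)=\frac1{\pi z}*u$ and $Pu=0$, for $u$ of type $(0,0)$ or $(1,0)$. On compactly supported forms, $[\bar\partial,P]=1$ and $[\partial,P]=0$. Let $\psi,\psi'$ be cut-off functions in a chart, with $\psi'=1$ on the support of $\psi$. Then $\psi'P\psi$ is compact, and $[D,\psi'P\psi]$ is the sum of $\psi$ and of a compact operator that is affine in $(\hbar,\xi,\xi')$. On the diagonal blocks, let $K_\hbar$ be the sum of these operators over a partition of unity of $X_i$.

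Now consider a block $u^+$; the blocks $u^-$ are treated by the rotation $z\mapsto\ii z$. For $v\in\{\pm1,\pm\ii\}$, let $\partial_v=v\partial_z+\bar v\partial_{\bar z}$, and let $\iota_v$ be the contraction with $\iota_vdz=v$ and $\iota_vd\bar z=\hbar\bar v$. Then $[D_\hbar,\iota_v]=\hbar\partial_v+vz$. For $u$ supported in $\{\re(vz)>1/4\}$ and extended by zero, and for $\re(vz)\geq1/8$, put
\[
G_vu(z)=\int_0^\infty e^{-vz\tau+\hbar v^2\tau^2/2}\,u(z-\hbar\tau v)\,d\tau.
\]
For $v=\pm1$, the ray $z-\hbar\tau v$ is horizontal and leaves the support of $u$ before it leaves the square. For $v=\pm\ii$, it runs vertically away from the real axis, into the region where $u=0$. So $G_v$ preserves smoothness and the vanishing condition. Differentiating under the integral shows that $G_v$ inverts $\hbar\partial_v+vz$, and that it commutes with $\partial_{\bar z}$ and $\hbar\partial_z+z$. Hence $[D_\hbar,\iota_vG_v]=1$.

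With $z'=z-\hbar\tau v$, the exponent is $-\tau v(z+z')/2$. Its real part is at most $-\tau/8$ wherever the integrand is non-zero. So $\|G_v\|\leq8$, and $G_v$ is strongly continuous in $\hbar\geq0$ by dominated convergence.

Choose a partition of unity $\psi_0+\sum\psi_v=1$ on $\square_3$, with $\psi_0$ supported in $\{|z|<1/2\}$ and $\psi_v$ in $\{\re(vz)>1/4\}$. Choose corresponding functions $\psi_0'$ and $\psi_v'$, supported in $\{|z|<1\}$ and $\{\re(vz)>1/8\}$. Set
\[
K_\hbar=\psi'_0P\psi_0+\sum_v\psi'_v\iota_vG_v\psi_v.
\]
The terms of $1-[D,K_\hbar]$ that contain $P$ form $\sR$. Each of the others is a product of some $\iota_vG_v$, which has norm at most $16$, with $\xi$, with $\xi'$, or with $(\bar\partial+\hbar\partial)$ of a cut-off function. Their sum $\sS$ has norm at most $C(\kappa+\delta_0)$, for an absolute constant $C$.
\end{proof}

From now on \emph{small} means $\delta_0$-small. We decrease $\delta_0$ so that every small solution at $\hbar=0$ represents a sheaf.

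\subsection{Compactness}

\begin{lemma}\label{compact}
Let $\hbar_n\geq0$ tend to $0$, let $\xi_n\to\xi$ and $\xi'_n\to\xi'$ with small limits, and let $D_n$ and $D$ be the corresponding operators on $\A(\E,\E')$.
\begin{enumerate}
\item If $u_n\in\A^0$ is bounded and $D_nu_n$ converges, then a subsequence of $u_n$ converges to some $u$, and $Du=\lim D_nu_n$.
\item Assume that $\|D_n^2\|\to0$. If $u_n\in\A^1$ is bounded and $D_nu_n=0$, there is a bounded sequence $w_n\in\A^0$ such that a subsequence of $u_n-D_nw_n$ converges.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $u_n=(1-\sS_n)^{-1}(K_nD_nu_n+\sR_nu_n)$. The second factor has a convergent subsequence, and the first converges strongly. The equation passes to the limit in the sense of distributions.

(2) Let $\sT_n=\sR_n+\sS_n$, with strong limit $\sT$. Outside the disc of radius $1/8$, the spectra of these operators consist of isolated eigenvalues. Choose a circle $|\mu|=r$, with $1/4<r<1$, that misses the spectrum of $\sT$. For large $n$ the resolvents $(\mu-\sT_n)^{-1}$ are uniformly bounded on it. Otherwise, $\mu-\sT_n$ being Fredholm of index $0$, the argument of (1) would produce an eigenvector of $\sT$. Set
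\[
v_n=\frac1{2\pi\ii}\oint(1-\mu)^{-1}(\mu-\sT_n)^{-1}u_n\,d\mu.
\]
The resolvent identity gives
\[
(1-\sT_n)v_n=u_n+\frac1{2\pi\ii}\oint(\mu-\sS_n)^{-1}\sR_n(\mu-\sT_n)^{-1}u_n\,d\mu,
\]
and the last integral stays in a compact set.

The commutator $[D_n,\sT_n]=[K_n,D_n^2]$ is bounded and tends to $0$. The resolvent therefore preserves the domain of $D_n$, and its commutator with $D_n$ is $(\mu-\sT_n)^{-1}[D_n,\sT_n](\mu-\sT_n)^{-1}$. This is clear for large $\mu$, and follows in general by analytic continuation. Hence $D_nv_n\to0$. Since $(1-\sT_n)v_n=D_nK_nv_n+K_nD_nv_n$, we can take $w_n=K_nv_n$.
\end{proof}

We will often use (1) in the following form: non-zero morphisms $\xi_n\to\xi'_n$, rescaled to have norm $1$, subconverge to a non-zero morphism $\xi\to\xi'$.

\subsection{Charts}

Fix $F\in N$ and a small smooth representative $\xi$.

\begin{lemma}\label{correct}
If $\hbar$, $\|\xi'-\xi\|$ and $\|\Cu_\hbar(\xi')\|$ are small enough, there is a solution $\mathrm{cor}_\hbar(\xi')$ at $\hbar$ whose distance to $\xi'$ is $O(\|\Cu_\hbar(\xi')\|)$. It depends continuously on $(\hbar,\xi',\Cu_\hbar(\xi'))$, and holomorphically on the last two variables.
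\end{lemma}
\begin{proof}
Let $\A^2_0=\ker\Tr$, and let $\varpi$ be a projection onto it of norm at most $2$. On $\A^2_0$ we have $DK_\hbar=1-\varpi\sR-\varpi\sS$. At $(\hbar,\xi')=(0,\xi)$ the operator $D$ is onto $\A^2_0$. So we can approximate the compact operator $\varpi\sR$ by $DK'$, where $K'$ has finite rank and, by Lemma~\ref{dense}, smooth values. Put $\widetilde K=K_\hbar+K'$. Then $\|1-D\widetilde K\|\leq1/2$ on $\A^2_0$, for all $(\hbar,\xi')$ near $(0,\xi)$. The equation $\Cu_\hbar(\xi'+\widetilde Kf)=0$ reads
\[
f=(1-D\widetilde K)f-(\widetilde Kf)^2-\Cu_\hbar(\xi').
\]
By~\eqref{trace} the right-hand side lies in $\A^2_0$. It is a uniform contraction of a small ball, and its fixed point has the stated properties.
\end{proof}

Choose a space $H\simeq\C^d$ of smooth cocycles representing $H^1$. For $u$ in a small ball $B\subset H$, set $\xi(u,\hbar)=\mathrm{cor}_\hbar(\xi+u)$. Note that $\xi(u,0)=\xi+u+O(|u|^2)$. Let $F_u$ be the sheaf represented by $\xi(u,0)$, and for $\hbar>0$ let $\phi_\hbar(u)=\Mon_\hbar(\xi(u,\hbar))$.

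\begin{proposition}\label{charts}
For $B$ and $\hbar$ small enough, the following hold.
\begin{enumerate}
\item The map $u\mapsto F_u$ is a holomorphic chart of the moduli space of simple sheaves.
\item For $u\neq u'$ and $\hbar\geq0$, there is no non-zero morphism $\xi(u,\hbar)\to\xi(u',\hbar)$. For $\hbar>0$, the map $\phi_\hbar:B\to M$ is an open holomorphic embedding.
\item If $(\rho_n,\hbar_n)$ converges to $F_u$ with $u\in B$, then $\rho_n=\phi_{\hbar_n}(u_n)$ for large $n$, with $u_n\to u$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The $F_u$ form a holomorphic family over a smooth base, and its Kodaira--Spencer map at $0$ is bijective.

(2) Otherwise there are $u_n\neq u_n'$ and $\hbar_n$, all tending to $0$, and non-zero morphisms $g_n$. By Lemma~\ref{compact}, after rescaling, a subsequence of the $g_n$ tends to a non-zero scalar. Fix a continuous functional $\ell$ on $\A^0$ with $\ell(1)=1$. We may assume that $g_n=1+w_n$, with $w_n\to0$ and $\ell(w_n)=0$. Then
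\[
D_nw_n=\xi(u_n,\hbar_n)-\xi(u'_n,\hbar_n).
\]
Divide by $t_n=\|w_n\|+|u_n-u'_n|$, and assume that $(u_n-u'_n)/t_n\to v\in H$. By Cauchy's estimates the right-hand side tends to $v$. By Lemma~\ref{compact} again, a subsequence of $w_n/t_n$ tends to some $w$ with $Dw=v$ and $\ell(w)=0$. This forces $v=0$ and $w=0$, whereas $\|w\|+|v|=1$.

By Proposition~\ref{betti}, $\phi_\hbar$ is thus an injective holomorphic map between manifolds of dimension $d$, hence an open embedding.

(3) By Remark~\ref{anyrep}, $\rho_n$ comes from solutions $\xi_n\to\xi(u,0)$. Along the segment from $\xi(u,\hbar_n)$ to $\xi_n$, the value of $\Cu_{\hbar_n}$ at time $\tau$ is $-\tau(1-\tau)(\xi_n-\xi(u,\hbar_n))^2$. Applying $\mathrm{cor}_{\hbar_n}$ gives paths of solutions with the same endpoints, and these paths converge uniformly to $\xi(u,0)$.

Let $B'\Subset B$ be a ball centred at $u$. If the images of the paths in $M$ met $\phi_{\hbar_n}(\partial B')$ for infinitely many $n$, we would get in the limit a non-zero morphism $F_u\to F_{u'}$ with $u'\in\partial B'$. This contradicts (2). So for large $n$ the image of the path stays in the open set $\phi_{\hbar_n}(B')$. As $B'$ is arbitrary, we are done.
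\end{proof}

\section{Growth of the monodromy}\label{sec:growth}

\begin{theorem}\label{growth}
Assume that $(\rho_n,\hbar_n)$ converges to a sheaf $F$ that has a small representative. Then $F$ is supported on $X$ if and only if $\hbar_n\log(1+|\rho_n|)\to0$.
\end{theorem}

\subsection{The upper bound}

Assume that $F$ is supported on $X$, and let $\delta>0$. By Proposition~\ref{dolbeault} and Remark~\ref{anyrep}, $\rho_n$ comes from solutions converging to a $\delta$-small one. By Gronwall's lemma, transport for $\nabla^i$ along a fixed path is $O(e^{C\delta/\hbar_n})$, with $C$ independent of $\delta$. The same holds for $\nabla^e$ along the two diagonals of $\square_3$, because $\re(z\,dz)$ vanishes on them.

The maps $a_e$ and $b_e$ are composites of transports between corners and of projections onto $\E_s$ or $\E_t$ at corners. Since $\nabla^e$ is flat, these transports can be taken along the diagonals. So all the matrices of $\rho_n$, together with the inverses occurring in~\eqref{relation}, are $O(e^{C\delta/\hbar_n})$. The coordinates on $M$ are polynomials in their entries, and $\delta$ is arbitrary. Hence $\hbar_n\log(1+|\rho_n|)\to0$.

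\subsection{The converse}

Assume now that $\hbar_n\log(1+|\rho_n|)\to0$, and take solutions $\xi_n$ converging to a small representative of $F$. Fix a non-principal ultrafilter. The \emph{exponent} of a sequence $c_n$ of numbers or matrices is the limit of $\hbar_n\log|c_n|$ along it. The sequences of numbers of exponent $\leq0$ form a ring $\OO$. Its quotient by those of negative exponent is a field $\Bbbk\supset\C$. We denote reduction by a bar, and often omit $n$.

Consider the infimum, over all choices of bases, of the norm of the tuple formed by the matrices of a representation and the inverses occurring in~\eqref{relation}. It is a locally bounded semi-algebraic function on $M$, so it is bounded by a power of $2+|\rho|$. We can thus choose bases of the $V_i$ in which all these matrices have entries in $\OO$. The reduction $\bar\rho$ is a representation of dimension $\alpha$ over $\Bbbk$, hence it is simple.

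We call \emph{pieces} the squares $\square_3$, one for each arrow, and the surfaces $X_i^\circ$ obtained from $X_i$ by removing the interiors of the squares $\square_2$.

\paragraph{Step 1: holomorphic frames on the pieces.}
On $X_i^\circ$, let $\Psi_i$ be the multivalued flat frame given by the basis of $V_i$. Over the support of $\omega_i$ we first subtract from $\nabla^i$ a fixed scalar primitive of $\omega_i$; this affects no exponent. Two branches of $\Psi_i$ differ by an element of $GL(\OO)$.

On a square, let $Y(z)$ be the evaluation map on $W=V_s\oplus V_t$. Each closed quadrant is adjacent to one of $W_r,W_l$ and to one of $W_u,W_d$. Let $\pi$ be the projection onto the first along the second. It has entries in $\OO$. On this quadrant put
\[
\Psi_e(z)=Y(z)\big(1-\pi+e^{z^2/2\hbar}\pi\big).
\]
For two neighbouring quadrants, with projections $\pi$ and $\pi'$, these frames differ by the factor
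\[
1+(1-e^{-z^2/2\hbar})(\pi'-\pi)\qquad\text{or}\qquad1+(e^{z^2/2\hbar}-1)(\pi'-\pi),
\]
according as their common half-axis is real or imaginary. Since $(\pi'-\pi)^2=0$, this factor lies in $GL(\OO)$ in a sector around that half-axis.

For each $j$, the exponent $f_j(z)$ of $\bigwedge^j\Psi(z)$ is therefore a well-defined function on each piece. The differential equation shows that it is Lipschitz or identically $-\infty$. It is also subharmonic. Indeed, $\Psi$ is holomorphic for operators $\bar\partial+\xi_n^{0,1}$ with uniformly bounded coefficients, and these have local holomorphic frames that are uniformly bounded together with their inverses. So $f_j$ is locally a uniform limit of subharmonic functions. This argument fails at the centre of a square, but a point is removable for continuous subharmonic functions.

\paragraph{Step 2: comparison on the overlaps.}
We claim that on $\square_3$, outside the interior of $\square_2$, the frames $\Psi_e$ and $\Psi_s\oplus\Psi_t$ agree up to factors in $GL(\OO)$ on both sides. By symmetry we only consider the region $x\geq2$, $y\geq0$. For $x\geq1$, the flat subbundle $W_u$ is the graph of a map $\eta:\E_s\to\E_t$ that vanishes for $y\geq1$. Up to a constant factor in $GL(\OO)$ on the right,
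\[
\Psi_e=\begin{pmatrix}1&0\\\eta&1\end{pmatrix}\begin{pmatrix}\Psi_s&0\\0&\Psi_t\end{pmatrix}.
\]
A point of the region with $y\leq1$ is reached from the line $y=1$ by a segment of direction $v=1-\ii$, on which $x\geq1$ and $\re(vz)=x+y\geq2$. Write $c=(\xi_n^{1,0}+\hbar\xi_n^{0,1})(v)$. Flatness of the graph gives
\[
\hbar\partial_v\eta+vz\,\eta+c_t\eta-\eta c_s=-c^+.
\]
Since $c$ is small, $\eta$ is bounded independently of $n$. This proves the claim.

\paragraph{Step 3: the maximum principle.}
Multiply all the bases by a common sequence of scalars, so that the maximum of $f_1$ over all pieces is $0$. Then each $\Psi(z)$ has a reduction $\overline\Psi(z)$, whose rank is the largest $j$ with $f_j(z)=0$. Since $f_j\leq0$, the strong maximum principle shows that this rank is constant on the interior of each piece. By Step 2 the maximum is attained in the interior of some piece, and then the rank is positive on some $X_i^\circ$.

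If a flat section has negative exponent at a point, it has negative exponent nearby. As the rank is constant, the kernel of $\overline\Psi_i(z)$ is locally constant. It is thus a monodromy invariant subspace $V'_i\subset\overline V_i$.

On the diagonals of a square, $|e^{z^2/2\hbar}|=1$, so $\overline Y(z)$ is defined and has the same rank as $\overline\Psi_e(z)$. By the same argument, its kernel is a constant subspace $W'\subset\overline W$ along the union of the two open diagonals. Near a corner $Y$ is block diagonal, so $W'$ is stable under the corresponding projection $\bar\pi$. The first quadrant gives $W'=V'_s\oplus V'_t$. In the second quadrant $\pi(0,v)=(bv,v)$, and in the fourth $(1-\pi)(v,0)=(v,-av)$. Hence $\bar bV'_t\subset V'_s$ and $\bar aV'_s\subset V'_t$.

So the $V'_i$ form a proper subrepresentation of $\bar\rho$, which must be zero. It follows that $\Psi_i(z)\in GL(\OO)$ in the interior of $X_i^\circ$, for every $i$. Transport along any segment there has exponent $0$.

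\paragraph{Step 4: nilpotency.}
Suppose that $\Phi_i$ has a non-zero eigenvalue at an interior point of $X_i^\circ$. Along a suitable segment starting there, flat sections satisfy $\hbar_n\dot f=J_n(\tau)f$, where $J_n\to J$ uniformly and $J(0)$ has an eigenvalue of real part $>c>0$. We may assume that no eigenvalue has real part $c$. By Lyapunov's theorem there is a hermitian matrix $\Theta$, with a positive eigenvalue, such that $\Theta(J(0)-c)+(J(0)-c)^*\Theta>0$. This inequality persists for $J_n(\tau)$, for large $n$ and small $\tau$. Then $\hbar_n\frac d{d\tau}(f^*\Theta f)\geq2c\,f^*\Theta f$, so that transport has positive exponent. This contradicts Step 3. Hence all the $\Phi_i$ are nilpotent, and Theorem~\ref{growth} is proved.\qed

\section{Existence of stable limits}\label{sec:limits}

\subsection{A first limit}

\begin{lemma}\label{first}
Let $\hbar_n>0$ tend to $0$. Every connected component of $M$ contains points $\rho_n$ such that $(\rho_n,\hbar_n)$ converges to a sheaf supported on $X$.
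\end{lemma}
\begin{proof}
Take $\rho$ in the component. For each arrow choose a block diagonal matrix $L$ with $e^{-2\pi\ii L}=(1+ba)^{-1}\oplus(1+ab)$. On $X_i$ minus the centres of the discs, take a connection with curvature $\omega_i$ and with the monodromy given by $\rho$. On the two punctured discs of $e$, identify these connections with the blocks of $d+L\,dz/z$.

The four subspaces of $V_s\oplus V_t$ defined by $a$ and $b$ as in~\S\ref{subsec:betti} are Stokes data at $w=\infty$ for the model
\[
d+L\,dw/w+\diag(0,w)\,dw,
\]
with trivial total monodromy. By the Malgrange--Sibuya theorem~\cite{Sib}, all Stokes data are realized by germs of meromorphic connections. Ours has trivial monodromy, so it extends to a connection on a vector bundle over $\mathbb P^1$ with no other pole. Split this bundle into line bundles. We obtain a holomorphic connection on the trivial bundle over $\C$, and isomorphisms
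\[
G_k(w)=w^J\big(C+O(1/w)\big)
\]
to it from the model, on open sectors containing the four closed quadrants. Here $J$ is an integral diagonal matrix and $C$ is invertible. The matrices $G_k^{-1}G_{k+1}$ are block unipotent: lower triangular near the real axis, and upper triangular near the imaginary axis.

Substitute $w=z/\sqrt\hbar$ and conjugate the connection by $\hbar^{J/2}$. We get a holomorphic connection $d+\hbar^{-1}\Phi_\hbar$ on $\Delta$. It is obtained from $d+L\,dz/z+\hbar^{-1}\diag(0,z)\,dz$ by the gauge transformations $\hbar^{J/2}G_k(z/\sqrt\hbar)$, which converge smoothly to $z^JC$ away from $0$. So $\Phi_\hbar$ converges away from $0$, and then on $\Delta$ by the maximum principle. The limit has eigenvalues $0$ and $z\,dz$.

Cut off the unipotent transition matrices near the axes. Outside $\square_{1/2}$ this gives a single smooth gauge $G_\hbar\to z^JC$. In this gauge the off-diagonal blocks of the connection satisfy the vanishing conditions of $\A$, and the diagonal blocks are those of the model. Extend the bundles on the $X_i$ over the squares in such a way that $z^JC$ extends to a smooth isomorphism. The only obstruction is a winding number, which we absorb in the degree of $\E_s$. For small $\hbar$ the $G_\hbar$ then extend too, and still converge.

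We have built solutions $\xi_\hbar$ that converge as $\hbar\to0$ to a representative of a sheaf supported on $X$. The representation $\Mon_\hbar(\xi_\hbar)$ differs from $\rho$ by conjugating each $(a_e,b_e)$ with elements of the centralizers of $1+b_ea_e$ and $1+a_eb_e$. These centralizers are connected, so it lies in the component of $\rho$.
\end{proof}

\subsection{Stable reduction}

\begin{proposition}\label{langton}
If $(\rho_n,\hbar_n)$ converges to a sheaf supported on $X$, then a subsequence converges to a point of $N$.
\end{proposition}
\begin{proof}
By~\eqref{trace}, every limit $F$ supported on $X$ has $\deg_\zeta F=0$. Let $m\geq0$ be the maximum of $\deg_\zeta$ on its subsheaves. A sum of maximizers is a maximizer, so there is a largest one, $F'$. The possible values of $m$ form a discrete set. Among all such limits of subsequences, choose $F$ for which $(m,\sum_i\rk_iF')$ is lexicographically minimal. If $m=0$, then $F\in N$. So suppose that $m>0$.

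Every non-zero subsheaf of $F''=F/F'$ has $\deg_\zeta<0$, and every quotient of $F'$ has $\deg_\zeta\geq0$. Thus $F''$ is pure and $\Hom(F',F'')=0$. Choose small representatives $\xi',\xi''$ of $F',F''$. By Proposition~\ref{dolbeault} and Remark~\ref{anyrep}, $\rho_n$ comes from solutions
\[
\xi_n=\begin{pmatrix}\xi'_n&\sigma_n\\\gamma_n&\xi''_n\end{pmatrix}\longrightarrow\begin{pmatrix}\xi'&\sigma\\0&\xi''\end{pmatrix}
\]
on $\E'\oplus\E''$. Let $D_n$ be the operator defined by $\xi'_n$ and $\xi''_n$ on $\A(\E',\E'')$. The equation gives $D_n\gamma_n=0$, and $\|D_n^2\|\to0$ by~\eqref{square}. Since $\Hom(F',F'')=0$, Lemma~\ref{compact}(1) gives $\|w\|\leq C\|D_nw\|$ for $w$ of degree $0$ and large $n$.

The gauge transformation $\left(\begin{smallmatrix}1&0\\w&1\end{smallmatrix}\right)$ changes the diagonal blocks by $O(\|w\|)$, and replaces $\gamma_n$ with
\[
\gamma_n^w=\gamma_n-D_nw-w\sigma_nw.
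\]
Fix a small $c>0$ and let $t_n=\inf_{\|w\|\leq c}\|\gamma_n^w\|$, so that $t_n\to0$. Applying $\Tr$ to the upper left block of the equation gives
\[
\Tr(\sigma_n\gamma_n^w)=-\hbar_n(\deg F'-\lambda\cdot\rk F').
\]
This is non-zero because $q$ is generic. Hence $t_n>0$.

If $\|w\|\leq c$ and $\|\gamma_n^w\|\leq2t_n$, the estimate above gives $\|w\|=O(\|\gamma_n\|)$. After a gauge transformation tending to $1$, we may therefore assume that
\[
\|\gamma_n\|\leq2t_n,\qquad\text{and}\qquad\|\gamma_n^w\|\geq t_n\ \text{ whenever }\|w\|\leq c/2.
\]
By Lemma~\ref{compact}(2) there is a bounded sequence $w_n$ such that, along a subsequence, $t_n^{-1}\gamma_n^{t_nw_n}$ tends to a cocycle $\gamma$. This cocycle is not exact. Otherwise there is a smooth $w$ with $\|\gamma-Dw\|<1$, and then $\|\gamma_n^{t_n(w_n+w)}\|<t_n$ for large $n$.

Apply the gauge transformation given by $t_nw_n$, and then conjugate by $\diag(t_n,1)$. The solutions now converge to $\left(\begin{smallmatrix}\xi'&0\\\gamma&\xi''\end{smallmatrix}\right)$, which represents a non-split extension
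\[
0\to F''\to\widetilde F\to F'\to0.
\]
Every subsheaf of $\widetilde F$ has $\deg_\zeta\leq m$, and in case of equality it injects into $F'$. Its rank is then smaller than that of $F'$, since otherwise it would map isomorphically to $F'$ and split the extension. This contradicts the minimality of $F$.
\end{proof}

\section{Comparison}\label{sec:comparison}

If $N$ is empty, so is $M$ by section~\ref{sec:limits}. We now assume that $N\neq\varnothing$.

\subsection{Embedding a neighbourhood of $N$}

Let $U$ be a neighbourhood of $N$ covered by finitely many of the charts of Proposition~\ref{charts}. After shrinking $U$, there is no non-zero morphism between two distinct points of $U$. Indeed, by Lemma~\ref{compact}, a sequence of counterexamples approaching $N$ would give a non-zero morphism between two points of $N$. These would coincide by stability, contradicting Proposition~\ref{charts}(2). The same lemma gives a non-zero morphism between any two non-separated points. So $U$ is a Hausdorff complex manifold of dimension $d$.

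The values of the differentials $\tr\Phi_i^k$ at points outside the discs are holomorphic functions on $U$. By noetherianity, after shrinking $U$, finitely many of them determine all the others. They define the \emph{Hitchin map} $h:U\to\C^m$. Since stability is an open condition, we may assume that $h^{-1}(0)=N$.

As $N$ is compact and $|h|^2$ is real analytic, we may further assume that there is $r_0>0$ such that the sets $U_r=\{|h|\leq r\}$ are compact for $r\leq r_0$, and that $|h|$ has no critical value in $(0,r_0]$. By \L ojasiewicz's theorem~\cite{Loj}, the gradient flow retracts $U_r$ and its interior onto $N$. Similarly, the polynomial $|\rho|^2$ has finitely many critical values on $M$. So for large $R$, the manifold $M$ is obtained from $M_R$ by adding an open collar.

By Proposition~\ref{charts}(3), the transition maps between the embeddings $\phi_\hbar$ attached to two charts converge to the identity as $\hbar\to0$, locally uniformly on the overlap. As they are holomorphic, the convergence is smooth. Patching them one chart at a time, by convex combinations in coordinates, gives smooth maps
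\[
\varphi_\hbar:U_{r_0}\longrightarrow M
\]
such that $\phi_\hbar^{-1}\varphi_\hbar$ tends smoothly to the identity in each chart. For small $\hbar$ they are embeddings. Indeed, they are embeddings on the members of a fixed open cover, and a failure of injectivity would give in the limit a non-zero morphism between distinct points of $U$.

\subsection{Proof of Theorem~\ref{main}}

If $F_n\to F$ in $U_{r_0}$ and $\hbar_n\to0$, then $(\varphi_{\hbar_n}(F_n),\hbar_n)$ converges to $F$. By compactness, the two directions of Theorem~\ref{growth} give the following.
\begin{itemize}
\item[(a)] For every $\delta>0$ there is $r>0$ such that $\varphi_\hbar(U_r)$ lies in the interior of $M_{\exp(\delta/\hbar)}$ for all small $\hbar$.
\item[(b)] For every $r\in(0,r_0]$ there is $\delta>0$ such that $\varphi_\hbar(\partial U_r)$ does not meet $M_{\exp(\delta/\hbar)}$ for all small $\hbar$.
\end{itemize}

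By Lemma~\ref{first} and Proposition~\ref{langton}, there is a sequence $\hbar_n\to0$ such that each of the finitely many components of $M$ contains points $\rho_n$ with $(\rho_n,\hbar_n)$ converging to a point of $N$. Let $r,\delta$ be as in (b), and let $\hbar=\hbar_n$ with $n$ large. Then $\rho_n$ lies in $\varphi_\hbar(U_r)$ by Proposition~\ref{charts}(3), and in $M_{\exp(\delta/\hbar)}$ by Theorem~\ref{growth}. So every component of $M_{\exp(\delta/\hbar)}$ meets $\varphi_\hbar(U_r)$ and avoids its boundary. Hence $M_{\exp(\delta/\hbar)}$ lies in the interior of $\varphi_\hbar(U_r)$.

Apply this conclusion, then (a), then this conclusion again. For one value of $\hbar$ we obtain
\[
M_{R'}\subset\varphi_\hbar(U_{r'})\subset M_R\subset\varphi_\hbar(U_r),
\]
where $R'$ is large and each set lies in the interior of the next. Let $Z_1,Z_2,Z_3$ be the cobordisms between the successive boundaries. Both $Z_1\cup Z_2$ and $Z_2\cup Z_3$ are cylinders. In the category of cobordisms up to diffeomorphism relative to the boundary, $Z_2$ thus has a left and a right inverse, hence a two-sided inverse $Z_2'$. Consider
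\[
U_{r'}\cup Z_2\cup Z_2'\cup Z_2\cup Z_2'\cup\cdots.
\]
Bracketed in one way, this manifold is $U_{r'}$ with an open collar. Bracketed in the other, it is $M_R$ with an open collar. Therefore $M$ is diffeomorphic to the interior of $U_{r'}$, and is homotopy equivalent to $N$.

It remains to describe the fibration. The Serre duality pairing $\Tr(uu')$ on $H^1$ is a non-degenerate holomorphic $2$-form on $U$. It is closed, because in each chart it is the pull-back of a constant form on $\A^1$. By the mean value property, the value of $\tr\Phi_i^k$ at a point is the integral of $\tr\Phi_i^k$ against a bump function. It depends only on $\xi^{1,0}$, so its hamiltonian vector field is represented by a form of type $(0,1)$. Any two such forms pair to zero. As in~\cite{Hit2}, the components of $h$ therefore Poisson commute. So $h$ has rank at most $d/2$, and every component of a fibre has dimension at least $d/2$.

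On the other hand, $N$ has the homology of the affine variety $M$, which vanishes above degree $d$. Since $N$ is compact, $\dim N\leq d/2$. By semicontinuity, for small $r_0$ all the fibres of $h$ in $U_{r_0}$ have pure dimension $d/2$. Thus $h$ is a proper lagrangian fibration onto its image.\qed

\subsection{Consequences}

Since $N$ is projective of pure dimension $d/2$, we get the following.

\begin{corollary}
The group $H_d(M,\Z)$ is free, with a basis indexed by the irreducible components of $N$. If $M$ is non-empty, there is a class in $H^2(M,\Z)$ whose $(d/2)$-th power is positive on every element of this basis.
\end{corollary}

Each side of Theorem~\ref{main} depends on choices that the other does not involve.

\begin{corollary}\label{cor:indep}
Write $\alpha=m\alpha_0$ with $\alpha_0$ indivisible.
\begin{enumerate}
\item The diffeomorphism type of $M$ depends on the generic parameter $q$ only through the primitive $m$-th root of unity $q^{\alpha_0}$.
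\item For a given degree, the homotopy type of $N$ is independent of the generic stability parameter $\zeta$, of the complex structures on the $X_i$, and of the discs used for the plumbing.
\end{enumerate}
\end{corollary}
\begin{proof}
If $q^{\alpha_0}=q'^{\alpha_0}$, we can choose logarithms with $\lambda\cdot\alpha=\lambda'\cdot\alpha$. The two varieties are then compared with the same manifold $U$. This proves (1), and (2) holds because $M$ does not depend on the listed choices.
\end{proof}

\subsection{Open questions}

The isomorphism $H^*(M)\simeq H^*(N)$ puts two filtrations on the same space: the weight filtration of $M$, and the perverse filtration of $h$. So the $P=W$ conjecture can now be stated for every quiver and every dimension vector. We expect it to hold, as it does for $\alpha=(1,\dots,1)$ by~\cite{DMS}, but we do not prove it.

Genericity of $q$ was used to ensure that $M$ is smooth and affine, in Step 3 of section~\ref{sec:growth}, and in Proposition~\ref{langton}. For a non-generic $q$ with a generic King stability $\theta$, the natural Dolbeault parameter is $\zeta=\re\lambda+\theta$, up to the sign convention for $\theta$. This case, and the singular one, remain to be treated.

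Finally, for $\hbar>0$ the functional $\Tr$ should induce, up to a scalar, the symplectic form on $M$ given by the Calabi--Yau structure of~\cite{BCS}. That form would then degenerate to the symplectic form of the integrable system.

\end{document}
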